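\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\title[Vacuum space-times without maximal hypersurfaces]{Asymptotically anti-de Sitter vacuum space-times without maximal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\Mod}{\mathcal{M}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{question}[Def]{Question}
\theoremstyle{plain}
\newtheorem{theo}[Def]{Theorem}
\newtheorem{prop}[Def]{Proposition}
\newtheorem{lemma}[Def]{Lemma}
\newtheorem{cor}[Def]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove that, in every space-time dimension at least five, there are smooth vacuum initial data with negative cosmological constant whose maximal globally hyperbolic development contains no maximal Cauchy hypersurface, and in fact no Cauchy hypersurface of constant mean curvature. The data can be chosen closed, or equal to Schwarzschild--anti-de Sitter data outside a compact set. It follows that the parametrization of the phase space of anti-de Sitter gravity by maximal hypersurfaces, which holds in dimension three, fails in these dimensions.
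\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

For $n\geq 2$, call \textbf{vacuum space-time} a connected time-oriented Lorentz manifold $(M,\g)$ of dimension $n+1$ such that $\Ric(\g)=-n\g$. This is Einstein's equation with cosmological constant $\Lambda=-n(n-1)/2$, and its simplest solution is the anti-de Sitter (AdS) space of curvature $-1$. Manifolds, tensors and hypersurfaces are always smooth.

\begin{Def}
A vacuum initial data set is a connected Riemannian $n$-manifold $(X,g)$ with a symmetric $2$-tensor $K$ such that
$$R(g)-|K|^2+(\tr K)^2=-n(n-1),\qquad \operatorname{div}K=d(\tr K).$$
It is \textbf{conformally compact} if $X$ is the interior of a compact manifold with boundary to which $\rho^2g$ extends as a $\mathcal C^2$ metric, where $\rho$ is a defining function of the boundary.
\end{Def}

By a theorem of Y. Choquet-Bruhat and R. Geroch \cite{CBG}, such data have a unique maximal globally hyperbolic vacuum development, which we call their \textbf{maximal development}. A space-like hypersurface is \textbf{maximal} if its mean curvature $H$ vanishes. This paper is about the following problem.

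\begin{question}\label{Q}
Does the maximal development of a closed, or conformally compact, vacuum initial data set always contain a maximal Cauchy hypersurface?
\end{question}

\medskip
\noindent\textbf{Existence results.}
When $n=2$, vacuum space-times have constant curvature, and T. Barbot, F. B\'eguin and A. Zeghib \cite{BBZ} gave a positive answer for closed data. With L. Andersson \cite{ABBZ}, they extended it to space-times of constant curvature in any dimension. F. Bonsante and J.-M. Schlenker \cite{BS} solved the corresponding asymptotic problem in AdS space. In variable curvature, the existence theorems of C. Gerhardt \cite{Ger}, K. Akutagawa \cite{Aku}, and P. Chru\'sciel and G. Galloway \cite{CG} assume either barriers or the compactness of a domain of dependence.

Question \ref{Q} is central to the canonical description of AdS gravity by E. Witten \cite[Sections 2.1 and 3.1]{Wit}, in which maximal hypersurfaces identify the phase space with a cotangent bundle. Witten explains that, beyond perturbation theory, this identification depends on a condition on singularities, which he compares to cosmic censorship. He also observes that Schwarzschild and Kasner singularities are harmless, since they repel hypersurfaces of large volume. This leaves open whether vacuum evolution can produce a harmful singularity from smooth data. The existence of maximal or constant mean curvature (CMC) hypersurfaces is also needed to define holographic complexity, see \cite{CEJN} and \cite[Appendix C]{BMRSS}.

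\medskip
\noindent\textbf{Non-existence results.}
For $\Lambda=0$, D. Witt \cite{Witt} found vacuum space-times without maximal hypersurfaces. Space-times without CMC Cauchy hypersurfaces were constructed by R. Bartnik \cite{Bar} with dust, and by P. Chru\'sciel, J. Isenberg and D. Pollack \cite{CIP} in vacuum (see also \cite{LO}). These examples rest on a topological obstruction: a maximal hypersurface would have non-negative scalar curvature. There is no such obstruction when $\Lambda<0$, since every closed manifold of dimension $n\geq3$ has a metric of scalar curvature $-n(n-1)$. In another direction, A. Rendall \cite{Ren} showed that the singularities of dust can stop a CMC foliation.

We give a negative answer to Question \ref{Q} in all space-time dimensions at least five.

\begin{theo}\label{ads}
Let $n\geq 4$ and $m>0$. There exists a conformally compact vacuum initial data set of dimension $n$ such that:
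\begin{itemize}
\item[i.] outside a compact set, it is one end of the time-symmetric slice of the Schwarzschild--AdS space-time of mass $m$;
\item[ii.] in its maximal development, the mean curvature of every space-like Cauchy hypersurface takes both positive and negative values.
\end{itemize}
If $n$ is even, the data can be chosen to agree with the Schwarzschild--AdS data on the whole exterior of the black hole and near its bifurcation sphere.
\end{theo}

In particular, there is no maximal and no CMC Cauchy hypersurface. No condition at infinity is imposed on the hypersurfaces in ii.

We deduce Theorem \ref{ads} from a more general statement. For $n\geq4$, fix a closed connected hyperbolic manifold $(F,g_F)$ of dimension $n-4$ (a point if $n=4$, a circle if $n=5$), and set
$$Z:=\big(\mathbb{CP}^2\#\overline{\mathbb{CP}^2}\big)\times F.$$
The notion of non-static domain is recalled in Definition \ref{staticdef}.

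\begin{theo}\label{main}
Let $n\geq 4$.
\begin{itemize}
\item[i.] The closed manifold $Z$ carries vacuum initial data with property ii.\ of Theorem \ref{ads}.
\item[ii.] Let $(X,g_X)$ be a closed or conformally compact connected $n$-manifold of scalar curvature $-n(n-1)$, and let $\Omega\subset X$ be a non-static domain. Then $X\#Z$ carries vacuum initial data with the same property which are equal to $(g_X,0)$ on $X\setminus\Omega$.
\end{itemize}
\end{theo}

The case $n=3$ of Question \ref{Q} is not covered by our method. We also make no claim on the stability of our examples, so a positive answer for generic data remains possible.

\medskip
\noindent\textbf{Conical singularities.}
Our space-times contain a totally geodesic hypersurface $\Sigma$ with two conical singularities. One of them forms from a smooth past, and the other one disappears in a smooth future. We show that a Cauchy hypersurface $S$ with $H\leq0$ cannot have any point of $\Sigma$ in its future. On the other hand, every Cauchy hypersurface has to pass below the first singularity.

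The local model is a Lorentzian cone over a conformally compact Einstein $4$-manifold, continued across its light cone like the ambient metric of C. Fefferman and C.R. Graham \cite{FG}. M. Anderson \cite{And} proposed such cones as a source of naked singularities. S. Cicortas \cite{Cic} proved that the cones over the Hawking--Page metrics do not give naked singularities in the usual sense. We use instead a Taub-bolt metric of zero mass, for which the continuation is analytic and reaches a moment of time symmetry.

The comparison of two hypersurfaces along a time-like geodesic of maximal length goes back to D. Brill and F. Flaherty \cite{BF}, and was used in the presence of conical singularities by J. Toulisse \cite[Section 5]{Tou}. Here the difficulty is to keep this geodesic away from the singularity. This comes from the strict inequality $\kappa<1$ of Lemma \ref{zeta}.

\section{Vacuum space-times}

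\subsection{The Cauchy problem}

A development of a vacuum initial data set is a vacuum space-time which contains it as a Cauchy hypersurface, with induced metric $g$ and second fundamental form $K$. Our convention is $K(v,v')=\g(\nabla_v\nu,v')$, where $\nu$ is the future unit normal, and $H=\tr K$.

\begin{theo}[Choquet-Bruhat, Geroch \cite{CBG}]\label{cbg}
Every vacuum initial data set has a development in which any other development embeds isometrically, by a map which preserves the time orientation and is the identity on the data.
\end{theo}

We use the following facts of causality theory, see \cite[Chapter 14]{ON}. The domain of dependence of a closed acausal space-like hypersurface is open and globally hyperbolic. If $S$ is a space-like Cauchy hypersurface of $M$, let $u(y)$ be the supremum of the lengths of the future-directed causal curves from $S$ to $y$, with $u=0$ outside the chronological future $I^+(S)$. Then $u$ is continuous, and for $y\in I^+(S)$ it is realized by a time-like geodesic $\gamma:[0,\ell]\to M$ of unit speed, orthogonal to $S$.

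Consider a variation of $\gamma$ whose initial point stays on $S$ and whose final point describes an affinely parametrized geodesic (possibly constant). Let $V$ be the component of the variation field orthogonal to $\gamma'$. The second derivative of the length is \cite[Chapter 10]{ON}
\begin{equation}\label{second}
\mathcal L''(0)=\int_0^\ell\Big(\g\big(\operatorname{Rm}(V,\gamma')\gamma',V\big)-|V'|^2\Big)-K_S\big(V(0),V(0)\big).
\end{equation}
The trace of the curvature term over $\gamma'^\perp$ is $\Ric(\gamma',\gamma')=n$.

\subsection{Time-symmetric data}

The pair $(g,0)$ is a vacuum initial data set if and only if $R(g)=-n(n-1)$. For such a metric, the equation $\Hess\phi-(\Delta\phi)g-\phi\Ric=0$ is equivalent to
\begin{equation}\label{static}
\Hess\phi=\phi\,(\Ric+ng),
\end{equation}
and it implies $\Delta\phi=n\phi$.

\begin{Def}\label{staticdef}
A solution of \eqref{static} is a \textbf{static potential}. A \textbf{non-static domain} is a non-empty connected open set, with compact closure and smooth boundary, on which the only static potential is zero.
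\end{Def}

We need the following gluing theorem \cite[Theorem 1.2]{CIP} (see also \cite[Theorem 1.6]{CEM}). It does not require completeness.

\begin{theo}[Chru\'sciel, Isenberg, Pollack]\label{gluing}
Let $(X_1,g_1)$ and $(X_2,g_2)$ be Riemannian manifolds of dimension $n\geq3$ and scalar curvature $-n(n-1)$, and let $\Omega_i\subset X_i$ be non-static domains. The connected sum of $X_1$ and $X_2$ at points of $\Omega_1$ and $\Omega_2$ carries a metric of scalar curvature $-n(n-1)$ which is equal to $g_i$ on $X_i\setminus\Omega_i$.
\end{theo}

\section{A vacuum space-time with a conical singularity}

From now on, $n\geq4$.

\subsection{A Taub-bolt metric}

Let $L$ be the quotient of $S^3$ by the subgroup of order $3$ of the Hopf circle. We write its metric of curvature $1$ as $\frac14(g_{S^2}+\sigma^2)$. Here $g_{S^2}$ is the pull-back of the metric of the unit $2$-sphere, and $\sigma$ is a connection form whose integral on a fiber of $L\to S^2$ is $4\pi/3$. For $N\in(1/4,1/3)$, set
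$$P(z):=z^2+(1-6N)z+N(1-3N)$$
and
\begin{equation}\label{h}
h:=\frac{z-N}{4zP(z)}\,dz^2+(z-N)\,g_{S^2}+\frac{4NP(z)}{z-N}\,\sigma^2 .
\end{equation}
As $P(0)>0$ and $P(N)=2N(1-4N)<0$, the roots of $P$ satisfy
\begin{equation}\label{roots}
0<z_-<N<z_+ .
\end{equation}
For $z>z_+$, the tensor $h$ is the Riemannian Taub--NUT--AdS metric with radial coordinate $\sqrt z$, NUT parameter $\sqrt N$ and mass zero. It satisfies $\Ric(h)=-3h$, see \cite{PP,CEJM}.

\begin{lemma}\label{bolt}
There exists $N\in(1/4,1/3)$ such that $h$ extends smoothly from $(z_+,\infty)\times L$ to the total space $B$ of the complex line bundle of degree $-3$ over $S^2$.
\end{lemma}

\begin{proof}
Let $\delta$ be the distance to $\{z=z_+\}$. Since $z_+$ is a simple root, $z$ is an even analytic function of $\delta$, and the coefficient of $\sigma^2$ is $c^2\delta^2+O(\delta^4)$ with
$$c=\frac{2\sqrt{Nz_+}\,P'(z_+)}{z_+-N}.$$
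So the fibers close up smoothly if $c\cdot4\pi/3=2\pi$. The number $y:=z_+-N$ is the positive root of $y^2=(4N-1)(y+2N)$. This equation gives $2z_+P'(z_+)=y(1+3y)$, and so
$$c^2=\frac{N(1+3y)^2}{N+y}.$$
When $N\to1/4$, we have $y\to0$ and $c\to1$. When $N\to1/3$, we have $y\to2/3$ and $c\to\sqrt3$. Hence $c=3/2$ for some $N$ in between.
\end{proof}

We fix such an $N$. The zero section $S^2\subset B$ is called the \textbf{bolt}. It is a totally geodesic round sphere. So the Einstein metric $h$ has a plane of positive curvature at each point of the bolt, and its Weyl tensor does not vanish there.

The next lemma connects the region $z>z_+$ to the region $z<0$ through $z=\infty$.

\begin{lemma}\label{zeta}
There exist $\kappa\in(0,1)$, an increasing analytic diffeomorphism $\zeta:(-\infty,1/z_+)\to(-1,\kappa)$ with $\zeta(0)=0$, and an analytic family $(G_\zeta)_{\zeta\in(-1,\kappa)}$ of Riemannian metrics on $L$ such that, for $\zeta=\zeta(1/z)$,
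\begin{equation}\label{normalform}
h=\frac{d\zeta^2}{4\zeta^2}+\frac{G_\zeta}{\zeta}.
\end{equation}
\end{lemma}

\begin{proof}
Set $w=1/z$ and
$$q(w):=\left(\frac{1-Nw}{(1-z_-w)(1-z_+w)}\right)^{1/2},\qquad k_w:=(1-Nw)g_{S^2}+\frac{4N}{q(w)^2}\,\sigma^2 .$$
Both are analytic and positive on $(-\infty,1/z_+)$, and $h=q^2dw^2/(4w^2)+k_w/w$. The function
$$\zeta_1(w):=w\exp\int_0^w\frac{q(s)-1}{s}\,ds$$
is analytic, has positive derivative, and satisfies $d\zeta_1/\zeta_1=q\,dw/w$. As $q/w$ is integrable near $-\infty$ and near $1/z_+$, the image of $\zeta_1$ is a bounded interval $(-a_-,a_+)$. We obtain \eqref{normalform} with $\zeta:=\zeta_1/a_-$, $G_\zeta:=(\zeta/w)k_w$ and $\kappa:=a_+/a_-$.

It remains to prove that $a_+<a_-$. If $q$ is replaced by $q_0:=(1-z_+w)^{-1/2}$, then $\zeta_1$ is replaced by
$$\frac{4w}{\big(1+\sqrt{1-z_+w}\big)^2},$$
whose image is $(-4/z_+,4/z_+)$. By \eqref{roots}, we have $q<q_0$ for $w>0$ and $q>q_0$ for $w<0$. So $\int_0^w(q-q_0)\,ds/s$ is a strictly decreasing function of $w$ which vanishes at $0$. It follows that $a_+<4/z_+<a_-$.
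\end{proof}

\subsection{The local model}

\

\medskip
\noindent\textbf{The base.}
Endow $\R^3$ with the form $\langle\cdot,\cdot\rangle=-df^2-dt^2+dx^2$, and let $\A$ be the part of the AdS plane $\{f^2+t^2-x^2=1\}$ given by
$$(f,t,x)=(\cos s\cosh\lambda,\ \sin s,\ \cos s\sinh\lambda),\qquad |s|<\pi/2,\ \lambda\in\R.$$
Its metric is $-ds^2+\cos^2s\,d\lambda^2$, and we orient time by $\partial_s$. Two points $p,p'\in\A$ are causally related if and only if $-\langle p,p'\rangle\leq1$. In this case, the longest causal curve between them is a geodesic segment, made of positive linear combinations of $p$ and $p'$. Its length is
\begin{equation}\label{dist}
d_\A(p,p')=\arccos\big(-\langle p,p'\rangle\big).
\end{equation}

By Lemma \ref{zeta}, the number $\beta:=(1-\kappa)/(1+\kappa)$ lies in $(0,1)$. Consider the wedge
$$W:=\{(f,t,x)\in\A:\ x>0,\ -x/\beta\leq t<x\}.$$
We call $\{t=-x/\beta\}$ its \textbf{edge} and $o:=(1,0,0)\notin W$ its \textbf{vertex}.

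\medskip
\noindent\textbf{The metric.}
Set $Q:=L\times F$. On $\{-x/\beta<t<0\}$, the function $\zeta:=(t+x)/(t-x)$ takes its values in $(-1,\kappa)$. On the product of this region with $Q$, we define the analytic Lorentz metric
\begin{equation}\label{model}
\g:=-ds^2+\cos^2s\,d\lambda^2+(t-x)^2G_\zeta+f^2g_F .
\end{equation}

Where $t<-x$, write $(f,t,x)=(\cos\tau,-\sin\tau\cosh\varrho,\sin\tau\sinh\varrho)$. Then $\zeta=e^{-2\varrho}$, and \eqref{normalform} gives
\begin{equation}\label{inside}
\g=-d\tau^2+\sin^2\tau\,h+\cos^2\tau\,g_F .
\end{equation}
The edge corresponds to $z=z_+$. By Lemma \ref{bolt}, $\g$ extends smoothly when we add a copy of $S^2\times F$ over each point of the edge.

Where $-x<t<0$, write $(f,t,x)=(\cosh r,\sinh r\sinh T,\sinh r\cosh T)$. Then $\zeta=-e^{2T}$ and
\begin{equation}\label{outside}
\g=dr^2+\sinh^2r\,(-h)+\cosh^2r\,g_F .
\end{equation}
Here $z$ is negative. Setting $z=-\vartheta^2$ with $\vartheta<0$, we get
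$$-h=-\frac{\vartheta^2+N}{P(-\vartheta^2)}\,d\vartheta^2+(\vartheta^2+N)g_{S^2}+\frac{4NP(-\vartheta^2)}{\vartheta^2+N}\,\sigma^2,$$
and the first term is $-dT^2$. By \eqref{roots}, this is an analytic Lorentz metric for all $\vartheta\in\R$, invariant under $\vartheta\mapsto-\vartheta$. Moreover, $\vartheta\mapsto T$ extends to an odd analytic diffeomorphism of $\R$. So \eqref{outside} extends $\g$ to $\{|t|<x\}\times Q$, where $t\mapsto-t$ is an isometry.

\begin{Def}
The \textbf{local model} is the space-time $(\Mod,\g)$ obtained in this way. We denote by $\pi:\Mod\to W$ the projection, which is a proper continuous map.
\end{Def}

\begin{prop}\label{propmodel}
The local model is a vacuum space-time with the following properties.
\begin{itemize}
\item[i.] The hypersurface $\{t=0\}=(0,\infty)\times Q$ is totally geodesic, with metric
$$g_0=d\lambda^2+\sinh^2\lambda\,h_0+\cosh^2\lambda\,g_F,\qquad h_0:=N\big(g_{S^2}+4(1-3N)\sigma^2\big).$$
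\item[ii.] The map $\pi$ sends future-directed causal curves to future-directed Lipschitz causal curves, and does not decrease their length. A time-like geodesic segment in $W$ lifts to a time-like curve of the same length, through any given point over one of its endpoints.
\item[iii.] For $y\in S^2\times F$, the full contraction of the Weyl tensor with itself tends to infinity along the time-like curve $\tau\mapsto(\tau,y)$ as $\tau\to0$.
\end{itemize}
\end{prop}

\begin{proof}
If $h$ is replaced by the hyperbolic metric, \eqref{inside} has constant curvature $-1$. By the curvature formulas for warped products, the curvature $4$-tensor of \eqref{inside} is therefore the sum of the tensor of constant curvature $-1$ and of $\sin^2\tau\,\mathrm{Weyl}(h)$. So $\Ric(\g)=-n\g$ on $\{t<-x\}$, and by analyticity on $\Mod$. The contraction in iii.\ is $|\mathrm{Weyl}(h)|_h^2/\sin^4\tau$, and the numerator is positive on the bolt.

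Item i.\ follows from \eqref{outside} and from the symmetry $t\mapsto-t$.

Away from the edge, $\g$ is the sum of the metric of $\A$ and of a Riemannian metric on the fibers, which gives the first part of ii. Near the edge, it follows from \eqref{inside}, because $\varrho$ is, up to an additive constant, the distance to the bolt in $B$, and so is $1$-Lipschitz. Finally, $\Mod$ is a quotient of $W\times Q$, and a segment is lifted by keeping the point of $Q$ fixed.
\end{proof}

In particular, $s$ is a time function on $\Mod$, and $R(g_0)=-n(n-1)$.

\begin{lemma}\label{conenonstatic}
The domain $(2,3)\times Q$ is non-static for $g_0$.
\end{lemma}

\begin{proof}
The Ricci tensor of the Berger metric $h_0$ has eigenvalues $6-1/N$ (twice) and $2/N-6$. So $E_0:=\Ric(h_0)-2h_0$ is traceless, and it vanishes nowhere since $N\neq1/4$. Comparing $g_0$ with the hyperbolic metric, we get $\Ric(g_0)+ng_0=g_0+E_0$.

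Let $\phi$ be a static potential, and restrict it to $(2,3)\times L\times\{y\}$ for some $y\in F$. The $\lambda\lambda$ component of \eqref{static} gives $\phi=\phi_1\cosh\lambda+\phi_2\sinh\lambda$, where $\phi_1,\phi_2$ are functions on $L$. For a vector field $v$ on $L$, the mixed component is $\partial_\lambda(v\phi)=\coth\lambda\;v\phi$, so $\phi_1$ is constant. The components tangent to $L$ then become
$$\sinh\lambda\,\big(\Hess_{h_0}\phi_2+\phi_2h_0\big)=(\phi_1\cosh\lambda+\phi_2\sinh\lambda)\,E_0 .$$
The coefficient of $\cosh\lambda$ gives $\phi_1=0$, and the trace gives $\Delta_{h_0}\phi_2=-3\phi_2$.

As $N>1/4$, the metric $h_0$ is at most $4N$ times the metric of curvature $1$ on $L$, and the two volume forms have constant ratio. The first positive eigenvalue of the latter metric is at least $8$, because no spherical harmonic of degree one descends to $L$. By the Rayleigh principle, the first positive eigenvalue of $h_0$ is at least $2/N>6$. So $\phi_2=0$.
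\end{proof}

\section{Existence of a singular maximal hypersurface}

For $a>0$, consider the neighborhood of the vertex in $W\cap\{t\leq0\}$ given by
$$W_a:=W\cap\{t\leq0,\ \lambda\leq a\}=\{t\leq0,\ x+\beta t\geq0,\ 0<x\leq f\tanh a\}.$$
These inequalities are linear, so $W_a$ contains each time-like segment whose endpoints are in $W_a$.

\begin{prop}\label{construction}
In both cases of Theorem \ref{main}, there are vacuum initial data on $Z$ (respectively on $X\#Z$, equal to $(g_X,0)$ on $X\setminus\Omega$) whose maximal development $M$ contains a totally geodesic space-like hypersurface $(\Sigma,g)$ with the following properties.
\begin{itemize}
\item[i.] $\Sigma$ is the union of a compact set, of the conformally compact ends of $X$ if there are any, and of two ends $\Sigma_\pm$ isometric to $((0,2)\times Q,g_0)$.
\item[ii.] For some $a_0\in(0,1)$, a neighborhood of $\pi^{-1}(W_{a_0})$ in $\Mod$ has two isometric embeddings in $M$, which restrict on $\{t=0\}$ to the identifications with $\Sigma_+$ and $\Sigma_-$. The first one preserves the time orientation and the second one reverses it.
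\end{itemize}
\end{prop}

The proof has three steps:
\begin{enumerate}
\item[\textbf{Step 1}] Close up the metric $g_0$, keeping its scalar curvature, to obtain $(\Sigma,g)$.
\item[\textbf{Step 2}] Find a space-like cap in $\Mod$ which passes below the vertex.
\item[\textbf{Step 3}] Replace the two tips of $\Sigma$ by caps, and embed $\Sigma$ in the development of the resulting data.
\end{enumerate}

\subsection{First step}

Let $Q'$ be a closed $(n-1)$-manifold with a metric $\gamma_1+\dots+\gamma_k$, where $k\geq2$ and the $\gamma_i$ are metrics on complementary subbundles of ranks $d_i\geq1$. Assume that, for each $\xi\in\R^k$, the metric $\gamma(\xi):=\sum e^{2\xi_i}\gamma_i$ has constant scalar curvature $R(\xi)$. Write $\xi_i=v+\omega_i$ with $\sum d_i\omega_i=0$, and set $|\omega|^2:=\sum d_i\omega_i^2$.

For a metric $d\lambda^2+\gamma(\xi(\lambda))$, the level sets of $\lambda$ have mean curvature $(n-1)v'$, and their second fundamental form has squared norm $(n-1)v'^2+|\omega'|^2$. By the Gauss and Riccati equations, the scalar curvature is $-n(n-1)$ if and only if
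\begin{equation}\label{ode}
2(n-1)v''=n(n-1)(1-v'^2)+R(\xi)-|\omega'|^2 .
\end{equation}
We stop the growth of $v$ by a short pulse in $\omega$, in the spirit of the time-symmetric waves of D. Brill \cite{Bri}.

\begin{lemma}\label{closing}
Let $\xi^0=(v^0,\omega^0)$ solve \eqref{ode} on $(\lambda_1,\infty)$, where $\lambda_1\geq-\infty$, and assume that $(v^0)'(\lambda_0)>0$. Then there exist $b>\lambda_0$ and a smooth solution $\xi$ on $(\lambda_1,2b-\lambda_1)$ such that $\xi=\xi^0$ for $\lambda\leq\lambda_0$ and $\xi(2b-\lambda)=\xi(\lambda)$.
\end{lemma}

\begin{proof}
Let $\theta:[0,1]\to[0,1]$ be smooth, equal to the identity near $0$ and constant near $1$. Let $\varpi$ be a smooth function with compact support in $(0,1)$ and values in $\{\sum d_i\omega_i=0\}$, such that $\int|\varpi'|^2=1$. It exists because $k\geq2$. Define $\alpha_0>0$ by $\alpha_0^2=4(n-1)(v^0)'(\lambda_0)$. For $\eta\in(0,1)$, $\alpha\in[0,\alpha_0]$ and $r\in[0,1]$, set
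$$\omega(\lambda_0+\eta r):=\omega^0\big(\lambda_0+\eta\theta(r)\big)+\alpha\sqrt\eta\,\varpi(r).$$
Then $\omega$ stays in a fixed compact set and, uniformly in $\alpha$,
$$\int_{\lambda_0}^{\lambda_0+\eta}|\omega'|^2=\alpha^2+O(\sqrt\eta).$$

Solve \eqref{ode} for $v$, with the same initial conditions as $v^0$ at $\lambda_0$. By uniqueness, $v=v^0$ near $\lambda_0$. As long as $|v-v^0(\lambda_0)|\leq1$ and $|v'|\leq2(v^0)'(\lambda_0)$, we have
\begin{equation}\label{pulse}
v'(\lambda)=(v^0)'(\lambda_0)-\frac1{2(n-1)}\int_{\lambda_0}^{\lambda}|\omega'|^2+O(\eta).
\end{equation}
For $\eta$ small, this improves both bounds strictly. So $v$ exists up to $b:=\lambda_0+\eta$, depends continuously on $\alpha$, and satisfies \eqref{pulse}. For $\eta$ small, $v'(b)$ is positive when $\alpha=0$ and negative when $\alpha=\alpha_0$. Choose $\alpha$ so that $v'(b)=0$.

Near $b$, the function $\omega$ is constant, so \eqref{ode} is autonomous and invariant under $\lambda\mapsto2b-\lambda$. Hence the extension of $\xi$ by reflection is a smooth solution.
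\end{proof}

We apply the lemma to $g_0$, with $\lambda_1=0$, $\lambda_0=3$, and the splitting of $TQ$ given by $g_{S^2}$, $\sigma^2$ and $g_F$ (the last one is omitted if $n=4$). We get a manifold $Y=(0,2b)\times Q$ of scalar curvature $-n(n-1)$, whose two ends are isometric to $((0,3)\times Q,g_0)$.

In case i.\ of Theorem \ref{main}, set $\Sigma:=Y$. In case ii., let $\Sigma:=X\#Y$ be given by Theorem \ref{gluing}, applied to $\Omega$ and to the domain $(2,3)\times Q$ of Lemma \ref{conenonstatic}. In both cases, $(\Sigma,g)$ has scalar curvature $-n(n-1)$ and satisfies item i.\ of Proposition \ref{construction}.

\subsection{Second step}

We use $(t,x)$ as coordinates on $W$. A level set $\{\tau=\tau_0\}$ is an arc of the hyperbola $t=-(x^2+\sin^2\tau_0)^{1/2}$. It leaves the edge at some $x=x_0$, with slope $-\beta$. Fix $\beta'\in(\beta,1)$, and choose $x_1>x_0$ and a smooth function $\chi$ on $[x_0,\infty)$ such that:
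\begin{itemize}
\item the graph $t=\chi(x)$ agrees with the hyperbola near $x_0$;
\item $|\chi'|\leq\beta'$;
\item $\chi<0$ on $[x_0,x_1)$ and $\chi=0$ on $[x_1,\infty)$.
\end{itemize}
The edge has slope $-1/\beta<-1$, so the graph does not meet it again. These conditions are preserved by the dilations of the $(t,x)$-plane (which change $\tau_0$), and the metric of $\A$ is $-dt^2+dx^2$ at the vertex. After a dilation, we may thus assume that the graph is space-like, and that its part over $[x_0,x_1]$ lies in $W\cap\{\lambda<1\}$.

Let $C\subset\Mod$ be the preimage of this part. Near the edge, it is an open subset of $\{\tau_0\}\times B\times F$. So $C$ is a smooth compact space-like hypersurface with boundary, which fits smoothly with $\{t=0,\ x\geq x_1\}$. It is diffeomorphic to the product of $F$ with the disk bundle of degree $-3$ over $S^2$.

Denote by $E\subset W$ the region between the graph and $\{t=0\}$:
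$$E:=\big(W\cap\{t\leq0,\ x\leq x_0\}\big)\cup\{\chi(x)\leq t\leq0,\ x_0\leq x\leq x_1\}.$$
It contains $W_{a_0}$ as soon as $\sinh a_0\leq x_0$.

\begin{lemma}\label{dependence}
Each past-inextendible causal curve in $\Mod$ which starts in $\pi^{-1}(E)$ stays in $\pi^{-1}(E)$ until it meets $C$, and it does meet $C$.
\end{lemma}

\begin{proof}
The function $s$ strictly decreases along the curve. So after an initial interval we have $s\leq-\delta$ for some $\delta>0$, and the curve can only leave $\pi^{-1}(E)$ through $C$. The set $\pi^{-1}(E\cap\{s\leq-\delta\})$ is compact, and $\Mod$ is strongly causal since it has a time function. So the curve has to leave this set.
\end{proof}

\subsection{Third step}

Take Gaussian coordinates in the maximal development of $(\Sigma,g,0)$. We obtain a vacuum metric $-ds^2+g_s$ on a neighborhood $\mathcal U=\{|s|<\epsilon(y)\}$ of $\{0\}\times\Sigma$ in $\R\times\Sigma$, where $\epsilon$ is a positive continuous function. By \eqref{model}, $s$ is also the Gaussian coordinate of $\{t=0\}$ in $\Mod$. So, by Theorem \ref{cbg}, we can shrink $\epsilon$ so that the part of $\mathcal U$ over each end $\Sigma_\pm$ is identified with a neighborhood of $\{t=0,\ \lambda<2\}$ in $\Mod\cap\{|t|<x\}$. For $\Sigma_-$, we compose this identification with $s\mapsto-s$.

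Using these identifications, attach to $\mathcal U$ a copy of $\Mod\cap\{\lambda<1\}$ along $\Sigma_+$, and a copy with the opposite time orientation along $\Sigma_-$. The result is Hausdorff, because a point of $\mathcal U$ which is not in one of the copies is separated from the points of that copy by the function $\lambda$. It is a vacuum space-time $M'$ in which $\Sigma$ is totally geodesic.

Let $\widehat\Sigma\subset M'$ be obtained from $\Sigma$ by replacing the part $\{x\leq x_1\}$ of each end $\Sigma_\pm$ by the corresponding copy of $C$. The double of the disk bundle of degree $-3$ is the non-trivial $S^2$-bundle over $S^2$. So $\widehat\Sigma$ is diffeomorphic to $Z$ in case i., and to $X\#Z$ in case ii. As a space-like hypersurface of $M'$, it carries smooth vacuum initial data, which are equal to $(g_X,0)$ on $X\setminus\Omega$ in case ii. Let $M$ be their maximal development.

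The hypersurface $\widehat\Sigma$ is a closed subset of $M'$, and separates it into a past side and a future side. A future-directed causal curve can only cross it from the first side to the second, so $\widehat\Sigma$ is acausal. Its domain of dependence in $M'$ is therefore a development, and embeds in $M$ by Theorem \ref{cbg}. By Lemma \ref{dependence}, this open set contains both copies of $\pi^{-1}(E)$, and so it contains $\Sigma$. This proves Proposition \ref{construction}. \qed

\section{Non-existence}

In this section, we finish the proof of Theorem \ref{main}. Let $M$ and $\Sigma$ be as in Proposition \ref{construction}. Reversing the time orientation of $M$ exchanges the roles of $\Sigma_+$ and $\Sigma_-$ and changes the sign of mean curvatures. So it is enough to prove the following.

\begin{prop}\label{nonexistence}
The space-time $M$ contains no space-like Cauchy hypersurface with $H\leq0$.
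\end{prop}

Let $S\subset M$ be a space-like Cauchy hypersurface, and let $u$ be the distance from $S$ defined in Section 2. We identify $\pi^{-1}(W_{a_0})$ with its image by the first embedding of Proposition \ref{construction}. The first two lemmas do not involve the mean curvature of $S$.

\begin{lemma}\label{below}
There exists $a\in(0,a_0)$ such that $\pi^{-1}(W_a)\subset I^+(S)$. Moreover, $u=0$ on $\Sigma_-\cap\{\lambda\leq a\}$.
\end{lemma}

\begin{proof}
For $y\in S^2\times F$, the time-like curve $\tau\mapsto(\tau,y)$ is future-directed when $\tau$ decreases. By Proposition \ref{propmodel}.iii, it has no future endpoint in $M$. As $S$ is a Cauchy hypersurface, the curve lies in $I^+(S)$ for $\tau$ small. Now $I^+(S)$ is open and contains its own future, and $S^2\times F$ is compact. So there is a point $p\in W_{a_0}$ on the edge such that $\pi^{-1}(p)\subset I^+(S)$.

The vertex is in the chronological future of $p$ in $\A$, and so is $W_a$ for $a$ small. The segment from $p$ to a point of $W_a$ stays in $W_{a_0}$. By Proposition \ref{propmodel}.ii, each point of $\pi^{-1}(W_a)$ is thus in the future of a point of $\pi^{-1}(p)$.

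The same argument for the second embedding shows that $\Sigma_-\cap\{\lambda\leq a\}$ lies in $I^-(S)$ for $a$ small.
\end{proof}

For $\lambda\in(0,a)$, let $U(\lambda)>0$ be the maximum of $u$ on $\{\lambda\}\times Q\subset\Sigma_+$.

\begin{lemma}\label{increasing}
There exists $\mu_0\in(0,a)$ such that $U$ is strictly increasing on $(0,\mu_0]$.
\end{lemma}

\begin{proof}
Set $\eta:=a/3$ and choose $\mu_0\in(0,\eta)$ such that
$$\tanh\mu_0<\frac{\beta\sin\eta}{\cosh a}.$$
This is possible because $\beta>0$, that is, because $\kappa<1$. Write $p_\lambda:=(\cosh\lambda,0,\sinh\lambda)$.

Let $0<\lambda<\mu\leq\mu_0$. Choose $y\in\pi^{-1}(p_\lambda)$ with $u(y)=U(\lambda)$, and follow a maximizing geodesic from $S$ to $y$ backwards. As long as $s\geq-\eta$, its projection satisfies $|d\lambda|\leq2|ds|$, so it stays in $W_a$. As $\pi^{-1}(W_a)$ is disjoint from $S$, the geodesic reaches a point $y_1\in\pi^{-1}(W_a)$ with $s=-\eta$. Set $p:=\pi(y_1)=(f,t,x)$. By Proposition \ref{propmodel}.ii, $p_\lambda$ is in the causal future of $p$ and
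$$U(\lambda)\leq u(y_1)+d_\A(p,p_\lambda).$$

Since $p\in W_a$, we have $x\geq\beta\sin\eta$ and $f\leq\cosh a$. So $x/f>\tanh\mu_0$, and the function
$$r\longmapsto-\langle p,p_r\rangle=f\cosh r-x\sinh r$$
is strictly decreasing on $[0,\mu_0]$. By \eqref{dist}, $p_\mu$ is in the chronological future of $p$, and $d_\A(p,p_\mu)>d_\A(p,p_\lambda)$. The segment from $p$ to $p_\mu$ lies in $W_a$. Its lift through $y_1$ ends on $\{\mu\}\times Q\subset\Sigma_+$, so
$$U(\mu)\geq u(y_1)+d_\A(p,p_\mu)>U(\lambda).\qedhere$$
\end{proof}

\begin{lemma}\label{bounded}
If $H\leq0$ on $S$, then $u\leq\pi/2$.
\end{lemma}

\begin{proof}
Let $\gamma:[0,\ell]\to M$ be a maximizing geodesic from $S$, and let $E_1,\dots,E_n$ be a parallel orthonormal frame of $\gamma'^\perp$. Apply \eqref{second} to the fields $V_i(r)=\cos(\pi r/2\ell)E_i(r)$, keeping the final point fixed. Summing over $i$, we get
$$0\geq\frac{n\ell}2\left(1-\frac{\pi^2}{4\ell^2}\right)-H(\gamma(0)),$$
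and so $\ell\leq\pi/2$.
\end{proof}

To handle the ends at infinity, we perturb $u$ as in the maximum principle of H. Omori \cite{Omo}. If there is no such end, set $\psi:=0$. Otherwise, let $\psi\geq0$ be a smooth function on $\Sigma$ which vanishes outside the conformally compact ends, and which is equal to $-\log\rho$ near infinity. With $\bar g=\rho^2g$, we have
$$\Hess_g(-\log\rho)=|d\rho|^2_{\bar g}\,g-\rho^{-2}d\rho^2-\rho^{-1}\Hess_{\bar g}\rho,$$
whose $g$-norm is bounded. So in all cases, $\Hess_g\psi\leq c\,g$ for some constant $c>0$.

\begin{proof}[Proof of Proposition \ref{nonexistence}]
Suppose that $H\leq0$ on $S$. Choose $\epsilon>0$ with $c\epsilon<U(\mu_0)$, and consider the continuous function $u-\epsilon\psi$ on $\Sigma$. It takes the value $U(\mu_0)>0$. It is smaller than $U(\mu_0)$ outside a compact set: in $\Sigma_+$ by Lemma \ref{increasing}, in $\Sigma_-$ by Lemma \ref{below}, and near infinity by Lemma \ref{bounded}. So it reaches its maximum at a point $y\in\Sigma$, and
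$$\ell:=u(y)\geq U(\mu_0).$$

Let $\gamma:[0,\ell]\to M$ be a maximizing geodesic from $S$ to $y$, and let $E_1,\dots,E_n$ be a parallel orthonormal frame of $\gamma'^\perp$. As $\gamma'(\ell)$ is transverse to $\Sigma$, there are real numbers $b_i$ such that
$$e_i:=E_i(\ell)+b_i\gamma'(\ell)\in T_y\Sigma.$$
Note that $g(e_i,e_i)=1-b_i^2\leq1$. Let $c_i$ be the geodesic of $\Sigma$ with initial velocity $e_i$. It is a geodesic of $M$, because $\Sigma$ is totally geodesic.

Consider a variation of $\gamma$ with variation field $r\mapsto E_i(r)+(b_ir/\ell)\gamma'(r)$, whose initial point stays on $S$ and whose final point is $c_i(\delta)$. For $\delta$ small, its length satisfies
$$\mathcal L_i(\delta)\leq u(c_i(\delta))\leq\ell+\epsilon\big(\psi(c_i(\delta))-\psi(y)\big),$$
with equality at $\delta=0$. So $\mathcal L_i''(0)\leq\epsilon\Hess_g\psi(e_i,e_i)\leq c\epsilon$. On the other hand, \eqref{second} gives
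$$\sum_{i=1}^n\mathcal L_i''(0)=n\ell-H(\gamma(0))\geq n\ell .$$
We obtain $U(\mu_0)\leq\ell\leq c\epsilon$, which contradicts the choice of $\epsilon$.
\end{proof}

\section{Consequences}

\subsection{Schwarzschild--AdS ends}

We now deduce Theorem \ref{ads} from Theorem \ref{main}. The time-symmetric slice of the Schwarzschild--AdS space-time of mass $m>0$ is $\R\times S^{n-1}$, with the metric
$$g_m=d\lambda^2+r(\lambda)^2g_{S^{n-1}}.$$
Here $r$ is the even positive function such that
$$r'^2=1+r^2-2mr^{2-n},\qquad r''=r+(n-2)mr^{1-n}.$$
The bifurcation sphere is $\{\lambda=0\}$, and the exterior of the black hole is $\{\lambda<0\}$. The metric $g_m$ is conformally compact, with $\rho=1/r$ near infinity.

\begin{lemma}\label{kottler}
For any open interval $I$, the static potentials of $g_m$ on $I\times S^{n-1}$ are multiples of $r'$.
\end{lemma}

\begin{proof}
The mixed components of \eqref{static} give $\phi=\phi_1(\lambda)+r(\lambda)\phi_2$, where $\phi_2$ is a function on $S^{n-1}$. The $\lambda\lambda$ component is
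$$\partial_\lambda^2\phi=\big(n-(n-1)r''/r\big)\phi.$$
Differentiating it along the sphere, we get $n(r''-r)\,d\phi_2=0$. So $\phi$ only depends on $\lambda$. Subtracting the last displayed equation from $\Delta\phi=n\phi$ gives $r'\phi'=r''\phi$. Hence $\phi/r'$ is constant on each side of $\lambda=0$. If $0\in I$, the two constants agree, because $\phi$ is $\mathcal C^1$ and $r''(0)\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ads}]
Let $X$ be the quotient of $(\R\times S^{n-1},g_m)$ by the free involution $(\lambda,y)\mapsto(-\lambda,-y)$. It has one end. Let $\Omega$ be the image of $\{|\lambda|<1\}$. A static potential on $\Omega$ lifts to an invariant multiple of $r'$, and $r'$ is odd. So $\Omega$ is non-static, and Theorem \ref{main}.ii gives the first statement.

Suppose now that $n$ is even. The Hopf fibration splits $TS^{n-1}$ into two subbundles, and the corresponding metrics $\gamma(\xi)$ are homogeneous and invariant under the antipodal map. Apply Lemma \ref{closing} to $g_m$, with $\lambda_1=-\infty$ and $\lambda_0=1$. We get a metric of scalar curvature $-n(n-1)$ on $\R\times S^{n-1}$ which is equal to $g_m$ for $\lambda\leq1$, and which is invariant under $(\lambda,y)\mapsto(2b-\lambda,-y)$. Let $X$ be the quotient, and let $\Omega$ be the image of $\{1/2<\lambda<2b-1/2\}$.

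By Lemma \ref{kottler}, the lift $\phi$ of a static potential on $\Omega$ is a multiple of $r'$ for $1/2<\lambda<1$. Extend it by the same formula, and by symmetry, to $[0,2b]\times S^{n-1}$. It satisfies $\Delta\phi=n\phi$ and vanishes on the boundary, so it is zero. Hence $\Omega$ is non-static. Theorem \ref{main}.ii then gives data which agree with $(g_m,0)$ on $\{\lambda\leq1/2\}$.
\end{proof}

\begin{rem}
For $n$ even, and in particular in space-time dimension five, both conical singularities are behind the horizon of an exact Schwarzschild--AdS black hole. So the existence of a maximal Cauchy hypersurface cannot be decided from the exterior region, and it is not enough to assume that the singularities are hidden from infinity.
\end{rem}

\subsection{The phase space}

Fix an $n$-manifold and, if it is not closed, asymptotically AdS conditions at infinity. Following \cite[Section 2.1]{Wit}, the phase space $\Phi$ is the set of maximal developments of vacuum initial data on this manifold. A point of the cotangent bundle $T^*(\mathsf{Conf}/\mathsf{Diff})$ is given by a conformal structure and a transverse traceless tensor. Solving the Lichnerowicz equation turns it into vacuum initial data with $\tr K=0$, and so into a point of $\Phi$. When $n=2$, this is how $\Phi$ is identified with a cotangent bundle.

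\begin{cor}
Let $n\geq4$. For the manifold $Z$, and for the manifolds of Theorem \ref{ads} with the standard conformal infinity $\R\times S^{n-1}$, some points of $\Phi$ do not come from $T^*(\mathsf{Conf}/\mathsf{Diff})$. These points can be chosen so that they are not represented by initial data of constant mean curvature either, and so that the volume of each of their space-like Cauchy hypersurfaces can be increased by a compactly supported deformation.
\end{cor}

\begin{proof}
Initial data form a Cauchy hypersurface of their development, so the first two assertions follow from Theorems \ref{ads} and \ref{main}. The last one follows from the first variation of the volume, since $H$ never vanishes identically.
\end{proof}

So the condition on singularities in \cite{Wit} cannot be removed in space-time dimension at least five, even for pure gravity and smooth data. The perturbative constructions of that paper are not affected.

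\end{document}
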